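\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathrm H}
\newcommand{\Tate}{\widehat{\mathrm H}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\GEN}[1]{\langle #1\rangle}
\newcommand{\cent}[2]{{\bf C}_{#1}(#2)}
\newcommand{\norm}[2]{{\bf N}_{#1}(#2)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

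\title{A positive answer to the Prime Graph Question}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite group and let $V(\Z G)$ be the group of normalized units of its integral group ring. We prove that $G$ and $V(\Z G)$ always have the same Gruenberg-Kegel graph and the same N-prime graph. This answers the Prime Graph Question of Kimmerle and the N-Prime Graph Question of Pacifici, del R\'io and Vergani. We also prove that every element of prime order of $V(\Z G)$ is conjugate in $\Q G$ to an element of $G$. These results come from one identity for the coefficients of a torsion unit, which we obtain by a cohomological argument without the classification of finite simple groups. As further applications, we solve the Spectrum Problem for the orders $p^hq$, and we show that a Frobenius subgroup of $V(\Z G)$ with kernel of prime order embeds in $G$ for a class of groups $G$ that includes the solvable ones.
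\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group, and let $V(\Z G)$ be the group of units of augmentation $1$ in $\Z G$. A long-standing problem is to decide how closely the torsion elements of $V(\Z G)$ resemble the elements of $G$. The \emph{First Zassenhaus Conjecture} asserted that each of them is conjugate in $\Q G$ to an element of $G$. F. Eisele and L. Margolis disproved it with a unit of order $7\cdot 19$ \cite{EM18}, but several weaker statements have remained open. We refer to \cite{MdR} for a survey.

One of them concerns the \emph{Gruenberg-Kegel graph} of a group. Its vertices are the primes that occur as orders of elements, and distinct primes $p$ and $q$ are adjacent when some element has order $pq$. W. Kimmerle asked the following in \cite{Kim}.

\medskip
\begin{quote}
{\bf Prime Graph Question (PQ):} Do $G$ and $V(\Z G)$ have the same Gruenberg-Kegel graph?
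\end{quote}
\medskip

Kimmerle settled the solvable case, and with A. Konovalov he reduced the question to almost simple groups \cite{KK}. Many of these have since been treated, for instance the alternating and symmetric groups \cite{BM}. M. Caicedo and Margolis proved that the two graphs have the same edges at $p$ when a Sylow $p$-subgroup of $G$ has order $p$ \cite{CM}.

E. Pacifici, \'A. del R\'io and M. Vergani \cite{PRV} introduced a finer invariant, the \emph{N-prime graph}. It has the same vertices, and it has an arc $q\to p$ (for $q\ne p$) when some element of order $q$ normalizes a subgroup of order $p$. Their \emph{N-Prime Graph Question} (NPQ) asks whether $G$ and $V(\Z G)$ have the same N-prime graph. They reduced it to almost simple groups, and answered it for solvable groups and for some almost simple families. B. Verbeken then showed that (NPQ) and (PQ) are equivalent for each group \cite{Ver}. Our main result answers both questions.

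\begin{maintheorem}\label{PQ}
{\rm (PQ)} and {\rm (NPQ)} hold for every finite group.
\end{maintheorem}

We derive this from a statement about torsion units of arbitrary order.

\begin{maintheorem}\label{identity}
Let $G$ be a finite group, let $u=\sum_{g\in G}u_g\,g\in V(\Z G)$ have finite order $n$, and let $p$ be a prime divisor of $n$. Then $u^{n/p}$ is conjugate in $\Q G$ to an element $a$ of $G$, and for every conjugacy class $K$ of $G$ we have
\[
\sum_{g\,:\;g^{n/p}\in K}u_g=\begin{cases}1&\text{if } a\in K,\\ 0&\text{otherwise.}\end{cases}
\]
\end{maintheorem}

The case $n=p$ deserves a separate statement.

\begin{maincorollary}\label{primeorder}
For every finite group $G$, each element of prime order of $V(\Z G)$ is conjugate in $\Q G$ to an element of $G$.
\end{maincorollary}

Eisele and Margolis proved this for units of order $p$ when a Sylow $p$-subgroup of $G$ has order $p$ \cite{EM25}. By their counterexample, it does not extend to units whose order is a product of two primes.

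The proof of Theorem~\ref{identity} uses the familiar double action module, that is, $\Z_pG$ viewed as a lattice for $\GEN u\times G$. We show that an indecomposable summand of this lattice is non-projective over at most one conjugacy class of subgroups of order $p$. This is a version for lattices of a special case of J. Carlson's theorem that the variety of an indecomposable module is connected \cite{Car}, combined with D. Quillen's description of the variety of a group \cite{Qui}. We give a direct proof. It follows that each sum in Theorem~\ref{identity} is the rank of a direct summand of the module of $G$-fixed points, and that module has rank $1$.

\smallskip
The \emph{Spectrum Problem} asks, more generally than (PQ), whether the order of every torsion element of $V(\Z G)$ is the order of an element of $G$. The answer is positive for prime-power orders \cite{CL} and, by a theorem of M. Hertweck, for solvable groups \cite{Her08}. We extend both results. Let us say that $G$ \emph{separates} an integer $n$ if the order of each composition factor of $G$ is divisible by at most one of the primes dividing $n$. A solvable group separates every $n$.

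\begin{maintheorem}\label{spectrum}
Let $G$ be a finite group, and suppose that $V(\Z G)$ has an element of order $n$. Then $G$ has an element of order $n$ in each of the following cases.
\begin{enumerate}[\upshape (a)]
\item $n=p^hq$, where $p$ and $q$ are distinct primes and $h\ge 1$.
\item $G$ separates $n$.
\end{enumerate}
\end{maintheorem}

We do not settle the Spectrum Problem in general. For arbitrary $G$, the smallest orders left open are $30$ and $36$ (see Remark~\ref{thirty}).

Finally, the \emph{Subgroup Isomorphism Problem} asks which finite groups $T$ embed in $G$ whenever they embed in $V(\Z G)$. Theorem~D of \cite{PRV} gives such an embedding when $G$ is solvable and $T$ is a Frobenius group $C_p\rtimes C_{q^k}$. We remove the restriction on the complement and weaken the one on $G$.

\begin{maintheorem}\label{frobenius}
Let $T$ be a Frobenius group with kernel of prime order, and let $G$ be a finite group that separates $|T|$. If $T$ embeds in $V(\Z G)$, then $T$ embeds in $G$.
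\end{maintheorem}

The authors of \cite{PRV} also ask about all groups $C_{p^h}\rtimes C_{q^k}$, for solvable $G$. We do not answer that question, but Proposition~\ref{metacyclic} gives such a subgroup in every finite group, up to the order of its center.

\section{Preliminary notation}

Throughout, $G$ is a finite group, and $v_g$ is the coefficient of $g$ in $v\in\Q G$. If $K$ is the conjugacy class of $b\in G$, the \emph{partial augmentation} of $v$ at $b$ is $\varepsilon_b(v)=\varepsilon_K(v)=\sum_{g\in K}v_g$. It does not change when $v$ is conjugated by a unit of $\Q G$. In particular, elements of $G$ that are conjugate in $\Q G$ are conjugate in $G$. We need three known facts.

\begin{theorem}\label{known}
Let $u\in V(\Z G)$ have finite order $n$.
\begin{enumerate}[\upshape (a)]
\item If $n>1$, then $u_1=0$ {\rm (Berman-Higman, \cite[(1.4)]{Seh})}.
\item If $\varepsilon_g(u)\ne0$, then $g^n=1$ {\rm (\cite[Theorem~2.3]{Her07})}.
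\item If $\varepsilon_g(u^d)\ge0$ for all $g\in G$ and all divisors $d$ of $n$, then $u$ is conjugate in $\Q G$ to an element of $G$ {\rm (\cite[Theorem~2.5]{MRSW})}.
\end{enumerate}
\end{theorem}

For $N\trianglelefteq G$, let $\varphi_N:\Q G\to\Q(G/N)$ be the natural map. Then $\varepsilon_{yN}(\varphi_N(v))$ is the sum of the $\varepsilon_K(v)$ over the classes $K$ of $G$ that meet $yN$. Together with Theorem~\ref{known}(b), this gives the following.

\begin{remark}\label{lift}
Let $v\in V(\Z G)$ have finite order $m$. If $yN$ has order $m$ and $\varepsilon_{yN}(\varphi_N(v))\ne0$, then $yN$ contains an element $b$ of order $m$ with $\varepsilon_b(v)\ne0$.
\end{remark}

Given a prime $p$, we write $R=\Z_p$ for the ring of $p$-adic integers. For a finite group $\Gamma$, an \emph{$R\Gamma$-lattice} is an $R\Gamma$-module $L$ that is free of finite rank over $R$. The Krull-Schmidt theorem holds for lattices, and an indecomposable lattice has a local endomorphism ring. We write $\chi_L$ for the character of $L$ and $L^N$ for the fixed points of a subgroup $N$. If $N\trianglelefteq\Gamma$ and $\gamma\in\Gamma$, then
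\begin{equation}\label{average}
\chi_{L^N}(\gamma)=\frac1{|N|}\sum_{g\in N}\chi_L(\gamma g).
\end{equation}
We call $L$ \emph{projective over} a subgroup $D$ if it is a projective $RD$-module. Let $\Gamma$ act on $A=\End_R(L)$ by conjugation, and put $\Tr_D(\alpha)=\sum_{d\in D}d\alpha d^{-1}$. Then $\Tr_D(A)$ is an ideal of $A^D$, and by Higman's criterion it contains $1$ if and only if $L$ is projective over $D$.

If $T$ is a finite subgroup of $V(\Z G)$, then $M=RG$ is a lattice for $T\times G$ under $(v,g)\cdot w=vwg^{-1}$. We identify $G$ with $1\times G$, so $M$ is free over $G$. A computation in the basis $G$ shows that
\begin{equation}\label{character}
\chi_M(v,g)=|\cent Gg|\,\varepsilon_g(v).
\end{equation}
Hence, for every union $S$ of conjugacy classes of $G$,
\begin{equation}\label{classsum}
\frac1{|G|}\sum_{g\in S}\chi_M(v,g)=\sum_{g\in S}v_g .
\end{equation}
For $N\trianglelefteq G$ we have $M^N\cong R(G/N)$, with $(v,g)$ acting as $(\varphi_N(v),gN)$. In particular, $T$ acts trivially on $M^G\cong R$.

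We write $\Tate^*$ for Tate cohomology, and we use its basic properties as presented in \cite[Chapter~VI]{Bro}.

\section{Units of prime order: Theorem~\ref{identity}}\label{sec3}

In this section $p$ is a fixed prime. We begin with two standard lemmas.

\begin{lemma}\label{vanishing}
Let $L$ be an $R\Gamma$-lattice, and let $\gamma\in\Gamma$ have order divisible by $p$. If $L$ is projective over the subgroup of order $p$ of $\GEN\gamma$, then $\chi_L(\gamma)=0$.
\end{lemma}

\begin{proof}
Let $y$ generate the Sylow $p$-subgroup of $\GEN\gamma$, say of order $p^e$, and put $z=y^{p^{e-1}}$. On $L/pL$ we have $z-1=(y-1)^{p^{e-1}}$. So, on a Jordan block of $y$ of size $s\le p^e$, the fixed space of $z$ has dimension $\min(s,p^{e-1})$. This is at least $s/p$, with equality only for $s=p^e$. As $L/pL$ is free over $\GEN z$, equality holds for every block. Thus $L/pL$ is free over $\GEN y$, and so is $L$. Therefore $L$ is projective over $\GEN\gamma$, and the character of a projective lattice vanishes on $p$-singular elements \cite[\S16.2]{Ser}.
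\end{proof}

Let $X=\GEN x$ be a group of order $p$. If $t$ generates $\HH^2(X,\Z)$, then $\HH^{2d}(X,\Z)$ is cyclic of order $p$ and generated by $t^d$, for every $d\ge1$. For an element $a$ of a finite group $Y$ with $a^p=1$, let $\iota_a:X\to Y$ be the homomorphism sending $x$ to $a$.

\begin{lemma}\label{chern}
Let $a,b\in Y$ satisfy $a^p=b^p=1$. If $\iota_a^*$ and $\iota_b^*$ agree on $\HH^{2d}(Y,\Z)$ for all $d\ge1$, then $a$ and $b$ are conjugate in $Y$.
\end{lemma}

\begin{proof}
A complex representation $\rho$ of a finite group $Y$ has Chern classes $c_d(\rho)\in\HH^{2d}(Y,\Z)$ (see the appendix of \cite{Ati}). They commute with pullback, and $c(\rho)=1+\sum_d c_d(\rho)$ is multiplicative on direct sums. For a linear character $\lambda$ we have $c(\lambda)=1+c_1(\lambda)$, and $c_1$ is an isomorphism from the group of linear characters onto $\HH^2(Y,\Z)$.

Let $\lambda$ be the linear character of $X$ with $c_1(\lambda)=t$. Given a representation $\rho$ of $Y$, write $\rho\circ\iota_a=\bigoplus_{j=0}^{p-1}m_j\lambda^j$. Reading coefficients modulo $p$, we get
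\[
\iota_a^*\,c(\rho)=\prod_{j=1}^{p-1}(1+jt)^{m_j}\quad\text{in }\F_p[t].
\]
By unique factorization, this polynomial determines $m_1,\dots,m_{p-1}$, and the degree of $\rho$ then determines $m_0$. Hence $\rho\circ\iota_a\cong\rho\circ\iota_b$. So every character of $Y$ takes the same value at $a$ and $b$.
\end{proof}

Now let $C$ be a finite cyclic group containing $X$, and put $\Gamma=C\times Y$. The subgroups of order $p$ of $\Gamma$ that do not lie in $Y$ are the groups
\[
D_a=\GEN{(x,a)},\qquad a\in Y,\quad a^p=1 .
\]
Whether a lattice is projective over $D_a$ depends only on the conjugacy class of $a$. The next result is the key step of the paper.

\begin{proposition}\label{connected}
Let $L$ be an indecomposable $R\Gamma$-lattice that is projective over $Y$. If $L$ is projective neither over $D_a$ nor over $D_b$, then $a$ and $b$ are conjugate in $Y$.
\end{proposition}

\begin{proof}
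Put $A=\End_R(L)$. Since $A$ is isomorphic to the tensor product of $L$ with its dual, it is projective over $Y$, and so $\Tate^*(Y,A)=0$. For a generator $c$ of $C$, consider the exact sequence of $\Z\Gamma$-modules
\[
0\longrightarrow\Z\longrightarrow\Z C\xrightarrow{\;c-1\;}\Z C\longrightarrow\Z\longrightarrow0 ,
\]
on which $Y$ acts trivially. Its class $\zeta\in\HH^2(\Gamma,\Z)$ is inflated from a generator of $\HH^2(C,\Z)$. The sequence splits over $\Z$, so it stays exact after tensoring with $A$. The two middle terms then become the module induced from $Y$ by $A$, whose Tate cohomology vanishes by Shapiro's lemma. The two connecting maps are therefore bijective. Up to sign, their composite is the cup product with $\zeta$, so
\[
\zeta\cup-\;:\;\Tate^i(\Gamma,A)\longrightarrow\Tate^{i+2}(\Gamma,A)
\]
is bijective for all $i$. Let $t$ be the restriction of $\zeta$ to $X\times1$. It generates $\HH^2(X,\Z)$.

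Take $d\ge1$ and $\eta\in\HH^{2d}(Y,\Z)$, and let $\tilde\eta$ be the inflation of $\eta$ to $\Gamma$. Recall that $\Tate^0(\Gamma,A)=A^\Gamma/\Tr_\Gamma(A)$. By the previous paragraph, there is $f\in A^\Gamma$ such that
\begin{equation}\label{defoff}
\zeta^d\cup[f]=\tilde\eta\cup[1]\quad\text{in }\Tate^{2d}(\Gamma,A).
\end{equation}
Choose integers $k_a$ and $k_b$ with $\iota_a^*\eta=k_at^d$ and $\iota_b^*\eta=k_bt^d$.

We restrict \eqref{defoff} to $D_a$, which we identify with $X$ by $x\mapsto(x,a)$. Then $\zeta$ restricts to $t$ and $\tilde\eta$ restricts to $k_at^d$, so $t^d\cup[f-k_a]=0$. The cup product with $t$ is bijective on the Tate cohomology of the cyclic group $D_a$, with any coefficients. Hence
\[
f-k_a\in\Tr_{D_a}(A).
\]
If $f-k_a$ were a unit of $A^\Gamma$, then the ideal $\Tr_{D_a}(A)$ of $A^{D_a}$ would contain $1$, and $L$ would be projective over $D_a$. So $f-k_a$ is a non-unit of $A^\Gamma$, and for the same reason so is $f-k_b$.

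The ring $A^\Gamma=\End_{R\Gamma}(L)$ is local, so the difference $k_a-k_b$ is a non-unit too. Thus $p$ divides $k_a-k_b$, which means that $\iota_a^*\eta=\iota_b^*\eta$. Since $\eta$ was arbitrary, Lemma~\ref{chern} completes the proof.
\end{proof}

We apply this to torsion units. For the rest of the section, let $u\in V(\Z G)$ have finite order $n$ divisible by $p$, put $x=u^{n/p}$, and let $Y$ be a subgroup of $G$. We view $M=RG$ as a lattice for $\Gamma=\GEN u\times Y$, and we fix a decomposition of it into indecomposable summands. All of them are projective over $Y$.

Let $K$ be a conjugacy class of $Y$ whose elements satisfy $a^p=1$; we allow $K=\{1\}$. Define $M_K$ to be the sum of those summands that are not projective over $D_a$ for $a\in K$. By Proposition~\ref{connected}, no summand belongs to $M_K$ for two different classes $K$.

\begin{lemma}\label{split}
Let $d$ divide $n/p$, and let $g\in Y$. Then
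\[
\chi_{M_K}(u^d,g)=\begin{cases}\chi_M(u^d,g)&\text{if } g^{n/(dp)}\in K,\\ 0&\text{otherwise.}\end{cases}
\]
\end{lemma}

\begin{proof}
The order of $\gamma=(u^d,g)$ is divisible by $p$. Let $Z$ be the subgroup of order $p$ of $\GEN\gamma$. By Lemma~\ref{vanishing}, only the summands that are not projective over $Z$ contribute to the trace of $\gamma$. If $Z\le Y$, there are none, and $\chi_{M_K}(\gamma)=0$. Otherwise $Z=D_a$ for some $a$. If $a\in K$, these summands are exactly those of $M_K$, and $\chi_{M_K}(\gamma)=\chi_M(\gamma)$. If $a\notin K$, none of them belongs to $M_K$, and $\chi_{M_K}(\gamma)=0$.

Suppose that $g^{n/d}=1$. Then $\gamma$ has order $n/d$, so $Z=D_a$ with $a=g^{n/(dp)}$, and the formula follows. Suppose that $g^{n/d}\ne1$. Then $\chi_M(\gamma)=0$ by \eqref{character} and Theorem~\ref{known}(b). We have seen that $\chi_{M_K}(\gamma)$ is either $0$ or $\chi_M(\gamma)$, so it is $0$, as required.
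\end{proof}

\begin{proof}[Proof of Theorem~\ref{identity}]
We take $Y=G$. Let $K$ be a class of elements $a$ with $a^p=1$, and let $r_K$ be the rank of $(M_K)^G$. Since $u$ acts trivially on $M^G$, every power of $u$ has trace $r_K$ on $(M_K)^G$. We compute this trace for $u$ and for $x$, using \eqref{average}, Lemma~\ref{split} (with $d=1$ and $d=n/p$) and \eqref{classsum}. The result is
\begin{equation}\label{rank}
\sum_{g\,:\;g^{n/p}\in K}u_g\;=\;r_K\;=\;\varepsilon_K(x).
\end{equation}
For all other classes $K$, the two outer terms of \eqref{rank} vanish by Theorem~\ref{known}(b). Thus every partial augmentation of $x$ is non-negative. As $x$ has prime order, Theorem~\ref{known}(c) shows that $x$ is conjugate in $\Q G$ to some $a\in G$. So $\varepsilon_K(x)$ is $1$ if $a\in K$ and $0$ otherwise, and the theorem follows.
\end{proof}

We record a consequence for later inductions.

\begin{lemma}\label{kernel}
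Let $N\trianglelefteq G$ with $N\le Y$, and assume that $\varphi_N(x)=1$. Then $p$ divides $|N|$, and $(M_{\{1\}})^N=0$.
\end{lemma}

\begin{proof}
By Theorem~\ref{identity}, $x$ is conjugate in $\Q G$ to some $a\in G$ of order $p$. Then $\varphi_N(a)=1$, so $a\in N$ and $p$ divides $|N|$.

By Lemma~\ref{split}, \eqref{character} and Theorem~\ref{known}(a), we have $\chi_{M_{\{1\}}}(x,g)=0$ for all $g\in Y$. So $x$ has trace $0$ on $(M_{\{1\}})^N$, by \eqref{average}. But $x$ acts trivially on $M^N$, and hence $(M_{\{1\}})^N=0$.
\end{proof}

\section{Orders of torsion units: Theorem~\ref{PQ} and Theorem~\ref{spectrum}}

Our first result in this section contains Theorem~\ref{spectrum}(a).

\begin{theorem}\label{coefficients}
Let $u\in V(\Z G)$ have finite order $n$, and let $e_n$ be the sum of the coefficients of $u$ at the elements of order $n$. Let $p$ and $q$ be distinct primes, and let $h\ge1$.
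\begin{enumerate}[\upshape (a)]
\item If $n=p^h$ or $n=pq$, then $e_n=1$.
\item If $n=p^hq$, then $e_n\equiv1\pmod p$.
\end{enumerate}
In all these cases $G$ has an element of order $n$.
\end{theorem}

\begin{proof}
Put $\sigma(d)=\sum_{g^d=1}u_g$. Theorem~\ref{known}(b) gives $\sigma(n)=1$. Theorem~\ref{identity}, applied with $K=\{1\}$, gives $\sigma(n/\ell)=0$ for every prime divisor $\ell$ of $n$.

If $n=p^h$, then $e_n=\sigma(n)-\sigma(n/p)=1$. If $n=p^hq$, then inclusion-exclusion yields
\[
e_n=\sigma(n)-\sigma(n/p)-\sigma(n/q)+\sigma(p^{h-1})=1+\sigma(p^{h-1}).
\]
For $h=1$ the last term is $u_1=0$, which proves (a). For (b) we use the standard congruence
\[
u^{p^j}\equiv\sum_{g\in G}u_g\,g^{p^j}\quad\text{modulo}\quad p\Z G+[\Z G,\Z G],
\]
as in \cite{CL}. Additive commutators have coefficient $0$ at $1$. Hence $\sigma(p^{h-1})$ is congruent modulo $p$ to the coefficient of $1$ in $u^{p^{h-1}}$, which is $0$ by Theorem~\ref{known}(a).
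\end{proof}

\begin{proof}[Proof of Theorem~\ref{PQ}]
Since $G\le V(\Z G)$, each graph of $G$ is a subgraph of the corresponding graph of $V(\Z G)$. By Theorem~\ref{coefficients}, the Gruenberg-Kegel graphs have the same vertices and the same edges. So (PQ) holds.

Now (NPQ) follows from \cite{Ver}, but Corollary~\ref{primeorder} also gives it directly. Let $u,v\in V(\Z G)$ have distinct prime orders $p$ and $q$, with $vuv^{-1}=u^r$. If $u$ and $v$ commute, then $G$ has an element of order $pq$, and so it has the arc $q\to p$. Otherwise $r$ has order $q$ modulo $p$. Let $a\in G$ be conjugate to $u$ in $\Q G$. Then $a$ and $a^r$ are conjugate in $\Q G$, hence in $G$. Thus $q$ divides $|\norm G{\GEN a}|$, and again $G$ has the arc $q\to p$.
\end{proof}

We prove Theorem~\ref{spectrum}(b) in a stronger form. The induction is modelled on Hertweck's in \cite{Her08}, with Lemma~\ref{kernel} in place of his $p$-adic conjugacy argument for normal $p$-subgroups.

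\begin{theorem}\label{separated}
Let $u\in V(\Z G)$ have finite order $n$, and assume that $G$ separates $n$. Then $\varepsilon_g(u)\ne0$ for some $g\in G$ of order $n$.
\end{theorem}

\begin{proof}
We use induction on $|G|$, the case $G=1$ being trivial. Let $N$ be a minimal normal subgroup of $G$, and let $m$ be the order of $\varphi_N(u)$. By induction there is $yN\in G/N$ of order $m$ with $\varepsilon_{yN}(\varphi_N(u))\ne0$. If $m=n$, we conclude by Remark~\ref{lift}.

Assume that $m<n$, and let $p$ be a prime divisor of $n/m$. Then $\varphi_N(u^{n/p})=1$, so $p$ divides $|N|$ by Lemma~\ref{kernel}. Since $G$ separates $n$, it follows that $n/m$ is a power of $p$.

We use the notation of Section~\ref{sec3} with $Y=G$. By Lemma~\ref{kernel} we have $(M_{\{1\}})^N=0$. So \eqref{average} shows that $\chi_{M_{\{1\}}}(u,g)$ sums to $0$ as $g$ runs over any coset of $N$. Let $S$ be the preimage in $G$ of the conjugacy class of $yN$. By Lemma~\ref{split} and \eqref{classsum},
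\[
\sum_{g\in S,\;g^{n/p}=1}u_g=0,\qquad\text{whereas}\qquad\sum_{g\in S}u_g=\varepsilon_{yN}(\varphi_N(u))\ne0 .
\]
Hence some $g\in S$ has $g^{n/p}\ne1$ and $\varepsilon_g(u)\ne0$. Its order is a multiple of $m$, divides $n$, and does not divide $n/p$. As $n/m$ is a power of $p$, this order is $n$.
\end{proof}

\begin{remark}\label{thirty}
The relations used for Theorem~\ref{coefficients} do not suffice for all orders. Let $n=30$, and let $e_d$ be the sum of the coefficients of $u$ at the elements of order $d$. The values
\[
(e_1,e_2,e_3,e_5,e_6,e_{10},e_{15},e_{30})=(0,2,-3,0,1,-2,3,0)
\]
add up to $1$, satisfy $\sigma(6)=\sigma(10)=\sigma(15)=0$, and satisfy $e_p\equiv0\pmod p$ for $p=2,3,5$. We do not know whether some unit realizes them.
\end{remark}

\section{Metacyclic subgroups: Theorem~\ref{frobenius}}

The proof of Theorem~\ref{frobenius} is an induction along a chief series, as in \cite[Theorem~5.2]{PRV}. Our first lemma handles the step at which the Frobenius kernel becomes trivial.

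\begin{lemma}\label{inkernel}
Let $u,v\in V(\Z G)$ have orders $p$ and $m$, where $p$ is a prime not dividing $m$, and suppose that $vuv^{-1}=u^r$. Let $N\trianglelefteq G$ satisfy $\varphi_N(u)=1$, and let $b\in G$ satisfy $b^m=1$ and $\varepsilon_{bN}(\varphi_N(v))\ne0$. Then there is $a\in N$ of order $p$ such that $bab^{-1}$ is conjugate to $a^r$ in $N$.
\end{lemma}

\begin{proof}
We use the notation of Section~\ref{sec3} with $Y=N$, so that $x=u$ and $\Gamma=\GEN u\times N$. The $p'$-element $\gamma=(v,b)$ acts on $M$ and normalizes $\Gamma$. By \eqref{character} for $G/N$, its trace on $M^N$ is non-zero. This trace is also the value at $\gamma$ of the Brauer character of $W=M^N/pM^N$.

We claim that $M$ has an indecomposable $R\Gamma$-summand $L$ with $L^N\ne0$ and $\gamma L\cong L$. Let $E=\End_{R\Gamma}(M)$, and let $J$ be its radical. The simple $E$-modules correspond to the isomorphism types of indecomposable summands of $M$: to $L$ corresponds the simple module $S_L$ that is not annihilated by the projection onto $L$. In particular, $S_L$ is a composition factor of $W$ only if $L^N\ne0$. Since $\gamma$ normalizes $E$, it acts on each semisimple $E$-module $J^iW/J^{i+1}W$, and it maps the $S_L$-isotypic component onto the $S_{\gamma L}$-isotypic component. If it fixed no non-zero component, then the Brauer character of $W$ would vanish at $\gamma$. This proves the claim.

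By the Krull-Schmidt theorem, we may take $L$ among the summands of our fixed decomposition. Since $u$ acts trivially on $L^N\ne0$, formula \eqref{average} shows that $\chi_L(u,g)\ne0$ for some $g\in N$. By Lemma~\ref{vanishing}, $L$ is not projective over $D_a$ for some $a\in N$, and $a\ne1$ by Lemma~\ref{kernel}. As $\gamma L\cong L$, the lattice $L$ is not projective over $\gamma D_a\gamma^{-1}=\GEN{(u^r,bab^{-1})}$ either. This subgroup is $D_{a'}$, where $(a')^r=bab^{-1}$. By Proposition~\ref{connected}, $a'$ is conjugate to $a$ in $N$.
\end{proof}

The second lemma is purely group theoretic. It extends Lemmas~3.2 and~5.1 of \cite{PRV}, where $m$ is a prime power.

\begin{lemma}\label{lifting}
Let $Y$ be a finite group and $N\trianglelefteq Y$. Suppose that $Y/N$ is a Frobenius group with kernel of prime order $p$ and complement $\GEN{bN}$ of order $m$, where $b$ has order $m$ and acts on the kernel as the $r$-th power map. If $|N|$ is divisible by at most one prime divisor of $pm$, then $bab^{-1}=a^r$ for some $a\in Y$ of order $p$.
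\end{lemma}

\begin{proof}
Let $Y$ be a minimal counterexample. Then no proper subgroup of $Y$ contains $b$ and maps onto $Y/N$. Choose a prime divisor $\ell$ of $pm$ such that no other prime divisor of $pm$ divides $|N|$.

The $\ell'$-part $b'$ of $b$ acts coprimely on $N$. So it normalizes a Sylow $\ell$-subgroup of $N$. Moreover, all such subgroups are conjugate under $\cent N{b'}$, and each contains a Sylow $\ell$-subgroup of $\cent N{b'}$ \cite[Section~8.2]{KS}. Their number is therefore prime to $\ell$, and the $\ell$-part of $b$ normalizes one of them, say $Q$. By the Frattini argument and minimality, $Q\trianglelefteq Y$. By the Schur-Zassenhaus theorem, $bQ$ lies in a complement of $N/Q$ in $Y/Q$. Minimality now gives $N=Q$, and clearly $N\ne1$.

Suppose that $\ell=p$, and let $P$ be the normal Sylow $p$-subgroup of $Y$. Then $\Phi(P)\le N$, and by Maschke's theorem $N/\Phi(P)$ has a $b$-invariant complement in $P/\Phi(P)$. By minimality this complement is the whole of $P/\Phi(P)$, so $P$ is cyclic. An element of order $p$ of $P$ then satisfies the conclusion, a contradiction.

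Thus $\ell\ne p$, and it suffices to show that $b$ normalizes a Sylow $p$-subgroup of $Y$. Let $W\le N$ be a minimal normal subgroup of $Y$. Since $Y/W$ is not a counterexample, $b$ normalizes $WP$ for some Sylow $p$-subgroup $P$. Hence $Y=WP\GEN b$ and $N=W$. The subgroup $\cent WP$ is normal in $Y$, and it is not $W$ because $P$ is not normal. So $\cent WP=1$, and $\norm YP$ is a complement of $W$ in $Y$.

After extending scalars, $W$ is a direct sum of eigenspaces for non-trivial characters of $P$, and $\GEN b$ permutes these characters semiregularly. So $W$ becomes a free $\GEN b$-module, and $\HH^1(\GEN b,W)=0$. Hence the complements $\GEN b$ and $\norm YP\cap W\GEN b$ of $W$ in $W\GEN b$ are conjugate. It follows that $b$ normalizes a conjugate of $P$, which is the final contradiction.
\end{proof}

The next statement implies Theorem~\ref{frobenius}, because a Frobenius group with kernel of prime order has cyclic complements.

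\begin{theorem}
Let $T=\GEN u\rtimes\GEN v\le V(\Z G)$ be a Frobenius group, where $u$ has prime order $p$, $v$ has order $m$, and $vuv^{-1}=u^r$. If $G$ separates $pm$, then $G$ has elements $a$ and $b$ of orders $p$ and $m$ such that $bab^{-1}=a^r$ and $\varepsilon_b(v)\ne0$.
\end{theorem}

\begin{proof}
We use induction on $|G|$. Let $N$ be a minimal normal subgroup of $G$, and put $\varphi=\varphi_N$. At most one prime divisor of $pm$ divides $|N|$.

Assume first that $\varphi(u)\ne1$. Then $\varphi$ is injective on $T$, and by induction $G/N$ has elements $\bar a$ and $\bar b$ that satisfy the conclusion for $\varphi(T)$. By Remark~\ref{lift}, the coset $\bar b$ contains an element $b$ of order $m$ with $\varepsilon_b(v)\ne0$. We obtain $a$ by applying Lemma~\ref{lifting} to the preimage of $\GEN{\bar a,\bar b}$.

Assume now that $\varphi(u)=1$. By Lemma~\ref{kernel}, $p$ divides $|N|$. So $|N|$ is prime to $m$, and by the same lemma $\varphi(v)$ has order $m$. Theorem~\ref{separated} for $G/N$ and Remark~\ref{lift} give $b\in G$ of order $m$ with $\varepsilon_b(v)\ne0$ and $\varepsilon_{bN}(\varphi(v))\ne0$. By Lemma~\ref{inkernel}, there are $a\in N$ of order $p$ and $c\in bN$ with $cac^{-1}=a^r$.

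Let $\pi$ be the set of prime divisors of $m$. Both the coset $bN$ and the automorphism $a\mapsto a^r$ have order $m$, so we may replace $c$ by its $\pi$-part. Then $\GEN b$ and $\GEN c$ are complements of $N$ in $N\GEN b$. By the Schur-Zassenhaus theorem they are conjugate under $N$, and since $bN=cN$, so are $b$ and $c$. Thus $a$ and $c$ satisfy the conclusion.
\end{proof}

We end with a result that needs no hypothesis on $G$. Its proof combines Theorem~\ref{coefficients} with the orbit count used for units of prime order in \cite[Lemma~4.2]{PRV} and \cite[Proposition~3.1]{Ver}.

\begin{proposition}\label{metacyclic}
Let $p$ and $q$ be distinct primes, and let $u,v\in V(\Z G)$ have orders $p^h>1$ and $q^k$, with $vuv^{-1}=u^r$. Then $G$ has an element $a$ of order $p^h$ and a $q$-element $b$ such that $bab^{-1}=a^r$.
\end{proposition}

\begin{proof}
Let $g\in G$ have order $p^h$. The character \eqref{character} is rational-valued, and $(u,g)$ and $(u^r,g^r)$ generate the same cyclic group. Therefore $\varepsilon_g(u)=\varepsilon_{g^r}(u^r)=\varepsilon_{g^r}(u)$.

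The $r$-th power map permutes the classes of elements of order $p^h$, and its orbits have $q$-power length. The partial augmentations of $u$ are constant on these orbits, and their sum over all these classes is $1$ by Theorem~\ref{coefficients}(a). So some class is fixed. That is, $cac^{-1}=a^r$ for some $a$ of order $p^h$ and some $c\in G$. We take $b$ to be the $q$-part of $c$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ati} M. F. Atiyah, \emph{Characters and cohomology of finite groups}, Publ. Math. Inst. Hautes \'Etudes Sci. 9 (1961), 23--64.

\bibitem{BM} A. B\"achle and L. Margolis, \emph{An application of blocks to torsion units in group rings}, Proc. Amer. Math. Soc. 147 (2019), 4221--4231.

\bibitem{Bro} K. S. Brown, \emph{Cohomology of Groups}, Springer, 1982.

\bibitem{CM} M. Caicedo and L. Margolis, \emph{Orders of units in integral group rings and blocks of defect 1}, J. Lond. Math. Soc. (2) 103 (2021), 1515--1546.

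\bibitem{Car} J. F. Carlson, \emph{The variety of an indecomposable module is connected}, Invent. Math. 77 (1984), 291--299.

\bibitem{CL} J. A. Cohn and D. Livingstone, \emph{On the structure of group algebras I}, Canad. J. Math. 17 (1965), 583--593.

\bibitem{EM18} F. Eisele and L. Margolis, \emph{A counterexample to the first Zassenhaus conjecture}, Adv. Math. 339 (2018), 599--641.

\bibitem{EM25} F. Eisele and L. Margolis, \emph{Units in blocks of defect 1 and the Zassenhaus conjecture}, arXiv:2212.06634.

\bibitem{Her07} M. Hertweck, \emph{Partial augmentations and Brauer character values of torsion units in group rings}, arXiv:math/0612429.

\bibitem{Her08} M. Hertweck, \emph{The orders of torsion units in integral group rings of finite solvable groups}, Comm. Algebra 36 (2008), 3585--3588.

\bibitem{Kim} W. Kimmerle, \emph{On the prime graph of the unit group of integral group rings of finite groups}, Contemp. Math. 420 (2006), 215--228.

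\bibitem{KK} W. Kimmerle and A. Konovalov, \emph{On the Gruenberg-Kegel graph of integral group rings of finite groups}, Internat. J. Algebra Comput. 27 (2017), 619--631.

\bibitem{KS} H. Kurzweil and B. Stellmacher, \emph{The Theory of Finite Groups: An Introduction}, Springer, 2004.

\bibitem{MRSW} Z. Marciniak, J. Ritter, S. K. Sehgal and A. Weiss, \emph{Torsion units in integral group rings of some metabelian groups II}, J. Number Theory 25 (1987), 340--352.

\bibitem{MdR} L. Margolis and \'A. del R\'io, \emph{Finite subgroups of group rings: a survey}, Adv. Group Theory Appl. 8 (2019), 1--37.

\bibitem{PRV} E. Pacifici, \'A. del R\'io and M. Vergani, \emph{The N-prime graph and the Subgroup Isomorphism Problem}, arXiv preprint, November 2025.

\bibitem{Qui} D. Quillen, \emph{The spectrum of an equivariant cohomology ring I, II}, Ann. of Math. (2) 94 (1971), 549--602.

\bibitem{Seh} S. K. Sehgal, \emph{Units in Integral Group Rings}, Longman, 1993.

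\bibitem{Ser} J.-P. Serre, \emph{Linear Representations of Finite Groups}, Springer, 1977.

\bibitem{Ver} B. Verbeken, \emph{The N-Prime Graph Question is equivalent to the Prime Graph Question}, arXiv:2607.29105.

\end{thebibliography}

\end{document}
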